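# Automorphic points on every component of a polarized Galois deformation space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hellmann, Margerin and Schraen proved that the Zariski closure of the automorphic points in a polarized deformation space is a union of irreducible components. Allen proved that every component contains an automorphic point, provided that there is a potentially diagonalizable automorphic lift and that the local deformation problems at $p$ are unobstructed. We remove the unobstructedness hypothesis in dimension $n$ whenever $p>n+1$ is unramified in the CM field, and in many ramified cases. This gives new cases of Chenevier's density conjecture and of the polarized form of Mazur's dimension conjecture. The main tool is a dimension inequality for intersections in singular local deformation spaces.

## 1. Introduction

Fix $n\ge2$ and a prime $p\nmid 2n$. Let $F$ be a CM field with maximal totally real subfield $F^+$. Assume that $\zeta_p\notin F$ and that the places of $F^+$ above $p$ split in $F$. Let $S$ be a finite set of finite places of $F^+$ containing those above $p$ and those ramified in $F$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbf Q_p$, with uniformizer $\varpi$ and residue field $k$. Write $\epsilon$ for the cyclotomic character and $\omega$ for its reduction.

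Let $\bar\rho:G_F\to\mathrm{GL}_n(k)$ be absolutely irreducible, unramified outside $S$, and polarized: it extends to a homomorphism from $G_{F^+}$ to the group $\mathcal G_n(k)$ of [CHT] with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$. **We assume throughout that $\bar\rho(G_{F(\zeta_p)})$ is adequate** in the sense of [T1].

Let $R$ be the universal ring of polarized deformations of $\bar\rho$ unramified outside $S$, and let $\mathfrak X$ be its rigid generic fibre. Put
$$D=[F^+:\mathbf Q]\,n(n+1)/2 .$$
A point is *automorphic* if it comes from a regular algebraic conjugate self-dual cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbf A_F)$. Chenevier [Ch1, Conj. 1.15] conjectured that, if there is an automorphic point, then those with $\pi$ unramified above $p$ are Zariski dense in $\mathfrak X$.

For each $v\mid p$ in $F^+$ fix a place of $F$ above it, and let $\bar\rho_v$ be the corresponding local representation.

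### Previous results

After the work of Gouvêa–Mazur [GM] and Böckle [B] for $\mathrm{GL}_2/\mathbf Q$, and of Chenevier [Ch1] for $n=3$, the best results I know for general $n$ are the following.

* Hellmann–Margerin–Schraen [HMS] show that the closure of the automorphic points of level prime to $p$ is a union of irreducible components. They assume

  **(U)** $F/F^+$ is unramified at all finite places, all places of $S$ split in $F$, and $[F^+:\mathbf Q]$ is even if $n\equiv2\pmod 4$.

  Hernandez–Schraen [HS] prove a similar statement for $p$ unramified, without Taylor–Wiles hypotheses.
* Allen [Al2, Thm. 1] shows that every component contains an automorphic point if $\bar\rho$ has a potentially diagonalizable (or ordinary) automorphic lift and $H^2(G_{F_v^+},\operatorname{ad}\bar\rho_v)=0$ for all $v\mid p$. The results on density in all of $\mathfrak X$ in [HMS] and [HS] rest on this local vanishing.
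* Without assuming automorphy, Allen [Al2, Thm. 3] shows that $R$ is a reduced flat complete intersection of dimension $1+D$ if $p>2(n+1)$ and no two Jordan–Hölder factors $\sigma,\sigma'$ of any $\bar\rho_v$ satisfy $\sigma'\cong\sigma(1)$.

Allen's local hypothesis makes the local lifting rings regular, so that Serre's dimension inequality applies. In the introduction to [Al2] he asks what happens when they are singular.

### New results

Let $K/\mathbf Q_p$ be finite. Consider three conditions on an $n$-dimensional mod $p$ representation $\bar\tau$ of $G_K$. Jordan–Hölder factors are taken over $\bar k$.

* **(L0)** $H^2(G_K,\operatorname{ad}\bar\tau)=0$. This is Allen's condition.
* **(L1)** $K\ne\mathbf Q_3$, and no Jordan–Hölder factor $\sigma$ satisfies $\sigma\cong\sigma(1)$.
* **(L2)** $\zeta_p\in K$, $[K:\mathbf Q_p]>n$, and no Jordan–Hölder factor has dimension divisible by $p$.

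Say that **(L)** holds if each $\bar\rho_v$ satisfies at least one of them.

An isomorphism $\sigma\cong\sigma(1)$ forces $\omega^{\dim\sigma}=1$. So (L1) holds for *every* $\bar\tau$ when $[K(\zeta_p):K]>n$. In particular, **(L) is automatic if $p>n+1$ is unramified in $F$.** For example, $\bar\rho_v=1\oplus\omega\oplus\dots\oplus\omega^{n-1}$ is allowed. Likewise (L2) holds for every $\bar\tau$ if $p>n+1$ and $\zeta_p\in K$, a case in which (L0) never holds.

**Theorem A.** *Assume (L) and one of the following:*

* **(H1)** *$\bar\rho$ has an automorphic lift that is potentially diagonalizable at all places above $p$;*
* **(H2)** *$p\ge 2(n+1)$.*

*Then $R$ is a reduced, $\mathcal O$-flat complete intersection of dimension $1+D$. Every irreducible component of $\operatorname{Spec}R$ contains a smooth characteristic zero point that is potentially diagonalizable with regular Hodge–Tate weights above $p$. Under (H1) this point is automorphic.*

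**Theorem B.** *Assume (L), (H1) and (U). Then the automorphic points of level prime to $p$ are Zariski dense in $\mathfrak X$, and hence in $\operatorname{Spec}R$.*

In low dimension, known results on potential diagonalizability supply (H1). Then "a union of irreducible components" in [HMS] becomes "the whole space".

**Corollary C.** *Let $n\in\{2,3\}$, and let $p\ge5$ be unramified in $F$. Assume (U) and that $\mathfrak X$ has an automorphic point. Then Chenevier's conjecture holds for $\mathfrak X$.*

I do not remove (H1) from Theorem B for $n\ge4$, nor the auxiliary hypothesis (U). For $p>n+1$, the only local case not covered is that of an obstructed $\bar\rho_v$ which has a factor $\sigma\cong\sigma(1)$, over a field with $1<[K(\zeta_p):K]\le n$.

### Method

As in [B], [AC] and [Al2], we intersect a component of $\operatorname{Spec}R$ with a local locus over which $R$ is known to be finite. The new point is to intersect in stages. We first require a canonical subrepresentation of $\bar\rho_v$ to lift. This may take $h$ more equations than expected, where $h$ is the generic dimension of an $H^2$. But if $h>0$, the subrepresentation and the quotient share constituents up to twist, and this saves more than $h$ equations later. There is one exception, in rank two over $\mathbf Q_p$. We treat it by a change of lattice in the style of Ribet's lemma.

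## 2. Preliminaries

Let $\mathcal C$ be the category of complete Noetherian local $\mathcal O$-algebras with finite residue field, with local homomorphisms. A *domain* means a domain in $\mathcal C$. A *finite extension* is an injective finite morphism, whereas a ring *finite over* $A$ need not contain $A$. A *point* of $A$ is a continuous $\mathcal O$-homomorphism $A\to\overline{\mathbf Q}_p$.

**Lemma 2.1.** *Let $\Lambda\to A$ be a morphism in $\mathcal C$ with $\Lambda$ regular, and let $J\subset\Lambda$ be a prime of height $h$. Then $\dim A/JA\ge\dim A-h$.*

*Proof.* After making an unramified extension of $\Lambda$ and adjoining variables, we may assume that $\Lambda\to A$ is surjective. Apply Serre's inequality [S, V, Thm. 3]. ∎

**Lemma 2.2.** *Let $Y$ be of finite type over $A\in\mathcal C$. Let $B=\widehat{\mathcal O}_{Y,y}$, where $y$ is a closed point above $\mathfrak m_A$.*

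*(a) If a prime $\mathfrak q\subset B$ has images $\xi\in Y$ and $\mathfrak p\subset A$, then*
$$\dim B/\mathfrak q\le\dim A/\mathfrak p+\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(\xi).$$

*(b) If $Y$ is proper and $\mathfrak p$ is in its image, one can choose $y$, and $\mathfrak q$ above $\mathfrak p$, with $\dim B/\mathfrak q\ge\dim A/\mathfrak p$.*

*Proof.* By the dimension formula [M, §15], the local ring of $\overline{\{\xi\}}$ at $y$ has dimension equal to the right side of (a). Its completion surjects onto $B/\mathfrak q$, which proves (a). For (b), take $\xi$ above $\mathfrak p$, a closed point $y\in\overline{\{\xi\}}$, and a component of maximal dimension of that completion. ∎

In §§2–5, $K$ is a $p$-adic field of degree $d$ over $\mathbf Q_p$. We write $G=G_K$, fix a Frobenius lift $\varphi\in G$, and put
$$t(m)=d\,m(m+1)/2,\qquad\text{so that}\qquad t(a+b)=t(a)+t(b)+dab .$$
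Representations over $A\in\mathcal C$ are continuous, on finite free modules, and of any rank. Conditions (L1) and (L2) refer to their reductions. The Hodge–Tate weight of $\epsilon$ is $+1$.

### Potential diagonalizability

We abbreviate "potentially diagonalizable" to PD; this includes being potentially crystalline. Coefficients are enlarged when necessary. We use three facts.

* **(P1)** A nonzero potentially crystalline lifting ring of rank $m$ and regular weight is $\mathcal O$-flat and equidimensional of dimension $1+(d+1)m^2-t(m)$ [K]. If an irreducible component has one PD point, all its points are PD [BLGGT, §1.4]. We then call it a *PD component*.
* **(P2)** Every mod $p$ representation has a PD lift of regular weight [EG, Thm. 6.4.4].
* **(P3)** Being PD is independent of the lattice. It is preserved by restriction, direct sums, and twists by potentially crystalline characters. A potentially crystalline extension of PD representations is PD [BLGGT, §1.4].

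In particular, an extension $0\to V\to W\to Q\to0$ of PD representations is PD if every weight of $V$ exceeds every weight of $Q$ by at least $2$. Indeed, over a field where $V$ and $Q$ are crystalline, the Bloch–Kato dimension formula gives $H^1_f=H^1$ for $\operatorname{Hom}(Q,V)$.

A representation over a domain $A$, possibly of characteristic $p$, is *of PD type* if its classifying map factors through a PD component. This property is preserved by pullback, and it can be tested after any injective morphism of domains. If $A$ has characteristic zero, it holds as soon as all points are PD with the same regular weights and the same inertial type. Applying this criterion to universal families shows that PD type is preserved by restriction to open subgroups, by Tate twists, and by unramified twists.

The residual Jordan–Hölder factors in §§2–4 lie in a fixed finite set of absolutely irreducible representations over $k$. Fix a lift $\tilde\sigma$ as in (P2) of each such $\sigma$. Fix $w_0\ge1$ such that all their weights lie in $[-w_0,w_0]$.

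### Factors and cost

Let $\rho$ be a representation over a domain $A$. Its absolutely irreducible constituents are defined over a finite extension of $\operatorname{Frac}A$. Their characteristic polynomials have coefficients in the integral closure $A'$ of $A$ in that field, and $A'$ is a finite extension of $A$.

The constituents therefore define pseudorepresentations (determinants in the sense of [Ch2]) over $A'$. These are continuous, because each constituent is an $A$-linear map on the finite $A$-module $A[\rho(G)]$. We call them the *factors* of $\rho$. A residually irreducible factor comes from a unique representation over $A'$ [Ch2, Thm. 2.22], with which we identify it.

**Definition.** Let $\rho$ be a representation over $A\in\mathcal C$. A prime $\mathfrak p\subset A$ is *controlled* for $\rho$ if $\varpi\in\mathfrak p$ and every factor of $\rho\bmod\mathfrak p$ is residually irreducible and of PD type. The *cost* $c(\rho)$ is the least $c\ge0$ such that every prime $\mathfrak p\ni\varpi$ is contained in a controlled prime $\mathfrak p'$ with
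$$\dim A/\mathfrak p'\ge\dim A/\mathfrak p-c .$$
The same definitions apply to any product of factors of $\rho$ that is defined over $A$.

The maximal ideal is controlled by (P2), so the cost is finite. We record two formal properties.

* **(C1)** A prime containing a controlled prime is controlled. Being controlled depends only on the set of factors up to Tate twist. Thus $c(\rho_1\oplus\rho_2)\le c(\rho_1)+c(\rho_2)$, and a repeated or Tate-twisted factor costs nothing more.
* **(C2)** For any morphism $A\to B$, a prime of $B$ is controlled if and only if its contraction is. This holds because factors commute with extension of fields, and PD type can be tested after an injection. By lying over and going up, finite extensions do not change the cost.

**Lemma 2.3.** *A factor $\Theta$ of dimension $m$ has $c(\Theta)\le dm^2$.*

*Proof.* Reducing modulo the given prime, we work over a domain $A$ of characteristic $p$. After a finite extension and an unramified twist, $\det\Theta(\varphi)$ equals its residual value $a\in k^\times$.

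The special fibre of the universal pseudodeformation ring has dimension $dm^2+1$ [BJ, main theorem]. The function $\det\Theta(\varphi)-a$ vanishes on none of its components, because components are stable under twisting by the universal unramified character. So $\Theta$ is pulled back from a local ring of dimension at most $dm^2$.

Let $\mathfrak p'\subset A$ be minimal over the image of a system of parameters of that ring. Then $\dim A/\mathfrak p'\ge\dim A-dm^2$. Moreover $\Theta$ is constant modulo $\mathfrak p'$, so $\mathfrak p'$ is controlled. ∎

## 3. Imposing a stable flag

**Lemma 3.1.** *Let $M$ be a representation of rank $e$ over $B\in\mathcal C$. There is a finite $B$-module $\mathcal E(M)$ such that*
$$\operatorname{Hom}_B(\mathcal E(M),N)=Z^1(G,M\otimes_BN)$$
*whenever $N$ is a finite $B$-module or a $B$-algebra in $\mathcal C$. It has a presentation with $(d+1)e$ more generators than relations.*

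*For a field $\kappa$ over $B$, put $Z(M,\kappa)=\operatorname{Hom}_B(\mathcal E(M),\kappa)$. This space is left exact in $M$ and embeds in the space of abstract cocycles $G\to M_\kappa$. Its dimension is*
$$\dim Z(M,\kappa)=(d+1)e+\dim\operatorname{Hom}_G(M_\kappa,\kappa(1)).\tag{1}$$

*Proof.* Since $\mathrm{cd}_pG=2$, the augmentation ideal of $\mathcal O[[G]]$ has a minimal resolution $0\to P_2\to P_1$ by compact projective modules. The functors $C^i=\operatorname{Hom}_{G,\mathrm{cts}}(P_i,-)$ are exact. They take finite modules to finite modules, by minimality and the finiteness of local Galois cohomology. Hence $C^i(M)$ is finite free over $B$, and $C^i(M\otimes N)=C^i(M)\otimes N$.

The map $\partial:C^1\to C^2$ has kernel $Z^1$ and cokernel $H^2$. Put $\mathcal E(M)=\operatorname{coker}(C^2(M)^\vee\to C^1(M)^\vee)$. The local Euler characteristic formula gives $\operatorname{rk}C^1(M)-\operatorname{rk}C^2(M)=(d+1)e$. Tate duality identifies $H^2(G,M)$ with the coinvariants $M(-1)_G$. These commute with $\otimes_B\kappa$, which gives (1).

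Finally, the entries of the universal cocycle generate $\mathcal E(M)$, by its universal property. This gives the embedding. ∎

**Lemma 3.2.** *Let $\rho$ be a representation over a domain $A$. Fix a stable flag in its reduction, with graded ranks $n_1,\dots,n_r$, and put $e=\sum_{i<j}n_in_j$. Let $B$ be the completed local ring, at this flag, of the projective $A$-scheme of stable flags. Let $\mathfrak q$ be a minimal prime of $B$. Let $\tau_1,\dots,\tau_r$ be the graded pieces over $\kappa(\mathfrak q)$, with $\tau_1$ the subobject. Then*
$$\dim B/\mathfrak q\ \ge\ \dim A-de-\sum_{i<j}\dim\operatorname{Hom}_G(\tau_j,\tau_i(1)).$$

*Proof.* Write $B=A[[z_1,\dots,z_e]]/I$, where the $z_i$ are coordinates on the flag variety. Choose a basis adapted to the universal flag, and let $P$ be the block upper triangular subgroup.

Modulo $I^2$, write $\rho(g)=(1+u(g))\pi(g)$, with $\pi(g)\in P$ and $u(g)$ strictly block lower triangular. Then $u$ is a cocycle with values in $M\otimes_BI/I^2$, where $M=\mathfrak{gl}/\operatorname{Lie}P$. Its entries generate $I/I^2$, so $\mathcal E(M)\to I/I^2$ is onto.

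The module $M$ has a filtration with graded pieces $\operatorname{Hom}(\tau_i,\tau_j)$ for $i<j$. By (1) and Nakayama's lemma, $I_{\mathfrak q}$ is generated by at most $(d+1)e+\sum_{i<j}\dim\operatorname{Hom}_G(\tau_j,\tau_i(1))$ elements. Apply Krull's height theorem in the catenary domain $A[[z_1,\dots,z_e]]$. ∎

**Lemma 3.3.** *Let $\rho$ be a representation over $A\in\mathcal C$. Suppose its reduction has $r$ Jordan–Hölder factors, all isomorphic to one $\sigma\not\cong\sigma(1)$ of dimension $m$. Put $e=m^2r(r-1)/2$. Then there is a prime $\mathfrak p$ with $\dim A/\mathfrak p\ge\dim A-de$ such that all factors of $\rho\bmod\mathfrak p$ are residually irreducible.*

*Proof.* Let $n=rm$. The group $H^2$ vanishes on every successive extension of copies of $\operatorname{ad}\sigma$. So the lifting ring $\Lambda$ is formally smooth of relative dimension $(d+1)n^2$.

Let $\Lambda'$ classify lifts together with a stable lift of a fixed composition series. For the same reason, $\Lambda'$ is formally smooth of relative dimension $(d+1)(n^2-e)+e$, and every $r$-tuple of lifts of $\sigma$ occurs as its graded pieces. At the generic point of $\Lambda'$ these pieces are therefore pairwise non-isomorphic, and there are only finitely many stable flags.

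By Lemma 2.2(a), the prime $J=\ker(\Lambda\to\Lambda')$ has height at most $de$. By properness, every geometric point of $V(J)$ has a stable flag with all graded ranks equal to $m$. Now apply Lemma 2.1. ∎

## 4. The local intersection theorem

**Theorem 4.1.** *(i) If $\rho$ has rank $n$ over $A\in\mathcal C$ and satisfies (L1) or (L2), then $c(\rho)\le t(n)$.*

*(ii) Let $A$ be a domain. For $1\le i\le s$, let $\rho_i$ be a representation of $G_{K_i}$ of rank $n_i$ over $A$ satisfying (L1) or (L2). Write $t_i$ for the function $t$ attached to $K_i$. Assume that*

* *(a) $\mathfrak m_A$ is the only prime containing $\varpi$ that is controlled for all the $\rho_i$;*
* *(b) $\dim A\ge1+\sum_i t_i(n_i)$.*

*Then $A$ has a point at which every $\rho_i$ is PD with regular weights.*

### Terminal representations

Call a rank $n$ representation $\rho$ over a domain $A$ *terminal* if, for every multiple $N$ of $p-1$, there is a domain $A'$ finite over $A$ such that:

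* $\dim A'\ge\dim A-t(n)$;
* every prime of $A'$ containing $\varpi$ is controlled for $\rho$;
* at every point of $A'$, $\rho$ is PD with regular weights in $[N-w_0,N+w_0]$.

**Lemma 4.2.** *A residually irreducible $\rho$ satisfying (L1) or (L2) is terminal.*

*Proof.* Let $\sigma$ be the reduction and $\Lambda$ its lifting ring. Under (L1), $\Lambda$ is formally smooth of relative dimension $(d+1)n^2$. A PD component through $\tilde\sigma(N)$ has codimension $t(n)$ by (P1). Apply Lemma 2.1.

Under (L2) we have $p\nmid n$. So $\Lambda$ is the completed tensor product of a fixed-determinant lifting ring with $\mathcal O[[G^{\mathrm{ab}}(p)]]$. The first ring is formally smooth, since $H^2(G,\operatorname{ad}^0\sigma)$ is dual to $H^0(G,\operatorname{ad}^0\sigma)=0$. Also $G^{\mathrm{ab}}(p)\cong\mu_{p^\infty}(K)\times\mathbf Z_p^{d+1}$.

Thus the components of $\Lambda$ are formally smooth of relative dimension $(d+1)n^2$. They are disjoint in characteristic zero, and finite order twists permute them transitively. Each therefore contains a PD component with the required weights. Apply Lemma 2.1 to one through which $\Lambda\to A$ factors. ∎

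**Lemma 4.3.** *Let $K=\mathbf Q_p$ with $p\ge5$. Let $\rho$ have rank two over a domain $A$, and suppose its reduction has a stable line $\chi$ with quotient $\chi\omega$. Let $I\subset A$ cut out the locus where this line lifts to a stable line. If some minimal prime of $I$ has height at least two, then $\rho$ is terminal.*

*Proof.* After a finite order twist we may assume $\chi=1$. Write $k_A$ for the residue field of $A$.

*Step 1: changing the lattice.* Choose $g_0$ with $\omega(g_0)\neq1$. Choose a basis diagonalizing $\rho(g_0)$ whose first vector lifts the given line. Then $I$ is generated by the entries $\rho_{21}(g)$.

For a linear form $\lambda$ on $I/\mathfrak m_AI$, the function $\lambda\circ\rho_{21}$ is a cocycle in $k_A(\omega)$ vanishing at $g_0$. It is a coboundary only if $\lambda=0$. Now $H^1(G,k_A(\omega))$ has dimension two, and $I$ needs at least two generators. Hence
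$$(I/\mathfrak m_AI)^\vee\xrightarrow{\ \sim\ }H^1(G,k_A(\omega)).$$
Choose generators $\gamma_0,\gamma_1$ of $I$ dual to a basis $\eta_0,\eta_1$, with $\eta_0$ peu ramifié and $\eta_1$ très ramifié.

These generators are parameters at a prime of height two, so they are analytically independent [M, Thm. 14.5]. With $z=\gamma_1/\gamma_0$, the ring $A[z]/\mathfrak m_AA[z]$ is therefore the polynomial ring $k_A[z]$. Let $B$ be the completion of $A[z]$ at $(\mathfrak m_A,z)$. The dimension formula gives $\dim B=\dim A$.

Over $B$ consider the representation
$$\rho'=\begin{pmatrix}\rho_{11}&\gamma_0\rho_{12}\\ \gamma_0^{-1}\rho_{21}&\rho_{22}\end{pmatrix}.$$
It has the same characteristic polynomials as $\rho$. Over $B/\mathfrak m_AB=k_A[[z]]$ it has subobject $\omega$, quotient $1$, and extension class $\eta_0+z\eta_1$. Its reduction $\bar\rho'$ is non-split and peu ramifié. Since $\omega^2\ne1$, we have $\operatorname{Hom}_G(\bar\rho',\bar\rho'(1))=0$. So the lifting ring $\Lambda$ of $\bar\rho'$ is regular.

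*Step 2: a cuspidal component.* Consider the potentially crystalline lifts of $\bar\rho'$ with weights $\{0,1\}$ and inertial type $\tilde\omega_2^{p-1}\oplus\tilde\omega_2^{1-p}$. Here $\tilde\omega_2$ is the Teichmüller lift of a fundamental character of level two. These lifts are irreducible, because their Weil–Deligne representations are. They are PD, as is every two-dimensional potentially Barsotti–Tate representation [GK, Lemma 4.4.1].

The corresponding cuspidal representation of $\mathrm{GL}_2(\mathbf F_p)$ has mod $p$ constituents $1$ and $\operatorname{Sym}^{p-3}\otimes\det$. We use the geometric Breuil–Mézard theorem for $p\geq 5$ and scalar endomorphisms [P, Thm. 1.1]. It shows that the special fibre of our locus is, as a set, the union of the special fibres of the crystalline loci of weights $\{0,1\}$ and $\{1,p-1\}$. (The determinant is fixed in [P]; we add an unramified twist.)

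The second locus is empty by Fontaine–Laffaille theory, since the reducible representation $\bar\rho'$ has no unramified subrepresentation. The first is the finite flat locus, which is nonempty since $\bar\rho'$ is peu ramifié.

Twist a component of our locus by $\epsilon^N$. We obtain a prime $J\subset\Lambda$ of height $3=t(2)$, with $V(J,\varpi)$ contained in the finite flat locus.

*Step 3: finiteness.* The representation $\rho'$ over $k_A[z]/(z^2)$ has the très ramifié extension $\eta_1$ as a subquotient, so it is not finite flat. Hence $J$ has nonzero image in $k_A[[z]]$, and $B/JB$ is finite over $A$. By Lemma 2.1 it has a quotient domain $A'$ with $\dim A'\ge\dim A-3$.

At a point of $A'$, the representation $\rho'$ is irreducible, so $\rho\cong\rho'$. It is PD with weights $\{N,N+1\}$. At a prime of $A'$ containing $\varpi$, the connected–étale sequence shows that the factors of $\rho'$ are unramified twists of $1$ and $\omega$. Such a prime is controlled. ∎

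### Obstructions lower the cost

In the next two lemmas, $A$ is a domain and all representations satisfy (L1). We assume Theorem 4.1(i), over all rings, in ranks smaller than those of the given representations. By (C2) we may assume that all their factors are defined over $A$, and that their constituents over $\operatorname{Frac}A$ are absolutely irreducible.

**Lemma 4.4.** *Let $W$ have rank $m$. Let $U$ be a subrepresentation or a quotient of $W\otimes\operatorname{Frac}A$, of rank $u\ge1$.*

*(a) Every prime $\mathfrak p$ controlled for the factors of $U$ lies in a prime $\mathfrak p'$ controlled for $W$ with*
$$\dim A/\mathfrak p-\dim A/\mathfrak p'\ \le\ t(m-u)+u(m-u)\ \le\ t(m)-t(u).$$

*(b) If $d=u=1$ and $m\ge2$, then $c(W)\le t(m)-1$.*

*Proof.* (a) Let $Y$ be the closure of $U$ in the Grassmannian of $W$. It is integral, and it is proper and surjective over $A$. Its tautological sequence is $G$-stable. The bundle extending $U$ has the same characteristic polynomials as $U$.

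Choose $B$ and $\mathfrak q$ above $\mathfrak p$ by Lemma 2.2(b). The other term $U^\circ$ of the tautological sequence is a representation of rank $m-u$ over $B$. By the inductive assumption, we can enlarge $\mathfrak q$ to a prime controlled for $U^\circ$, losing at most $t(m-u)$ dimensions.

Its contraction $\mathfrak p'$ is controlled for $W$, by (C1) and (C2). By Lemma 2.2(a), contracting loses at most the dimension $f$ of the fibre of $Y$ at $\mathfrak p'$. Finally $f\le u(m-u)$.

(b) Now $f\le m-1$. Moreover $f\le m-2$ unless $G$ acts by scalars on $W\bmod\mathfrak p'$.

Suppose first that the residual action is not scalar. Controlling the character $U$ costs at most $1$ by Lemma 2.3. The proof of (a) then gives $c(W)\le1+t(m-1)+(m-2)=t(m)-1$.

Suppose the residual action is scalar. Start with any $\mathfrak p\ni\varpi$ and run the proof of (a), applying Lemma 3.3 to $U^\circ$ over $B/\mathfrak q$ in place of the inductive assumption. We reach a prime $\mathfrak p'$ where all factors of $W$ are characters, losing at most $\binom{m-1}2+f$ dimensions.

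Each distinct character costs at most $1$. If $f=m-1$ there is only one, and otherwise there are at most $m$. Hence
$$c(W)\le\tbinom{m-1}{2}+\max(m,\,2m-2)=t(m)-1.\qquad∎$$

**Lemma 4.5.** *Let $V$ and $Q$ have ranks $a$ and $b$. Let $h=\dim\operatorname{Hom}_G(Q,V(1))$, computed over $\operatorname{Frac}A$. If $h>0$ and $(d,a,b)\ne(1,1,1)$, then*
$$c(V\oplus Q)<t(a)+t(b)-h .$$

*Proof.* Work over $\operatorname{Frac}A$. Let $U(1)\subset V(1)$ be the sum of the images of all $G$-maps $Q\to V(1)$. Let $U'$ be the quotient of $Q$ by the intersection of their kernels. Write $u$ and $u'$ for the ranks of $U$ and $U'$.

Then $U(1)$ is a quotient of $(U')^{\oplus h}$, and $U'$ embeds in $U(1)^{\oplus h}$. So $U(1)$ and $U'$ have the same set of factors. Let these have dimensions $m_i$, and multiplicities $x_i\ge1$ in $U(1)$ and $y_i\ge1$ in $U'$. Then
$$u=\sum x_im_i,\qquad u'=\sum y_im_i,\qquad h=\dim\operatorname{Hom}_G(U',U(1))\le\sum x_iy_i .$$

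Control each common factor once by Lemma 2.3. Then apply Lemma 4.4(a) to $V$ and to $Q$. This gives
$$c(V\oplus Q)\le t(a)+t(b)-d\,\Gamma,\qquad \Gamma=\tbinom{u+1}2+\tbinom{u'+1}2-\sum m_i^2 .$$

For positive integers $x,y,m$, the inequality $x^2+y^2\ge2xy$ yields
$$\tbinom{xm+1}2+\tbinom{ym+1}2-m^2-xy\ \ge\ (xy-1)(m^2-1)+\tfrac{(x+y)m}2-1 .$$
The right side is nonnegative, and it is zero only for $x=y=m=1$. The function $\binom{u+1}2$ is strictly superadditive. So $\Gamma\ge h$, with equality only if $u=u'=h=1$. This proves the lemma unless $d=u=u'=h=1$.

In that case $a\ge2$ or $b\ge2$. Suppose $a\ge2$; the other case is symmetric. Control $V$ at cost at most $t(a)-1$, by Lemma 4.4(b). This also controls $U'\cong U(1)$. Then control $Q$ at further cost at most $t(b)-1$, by Lemma 4.4(a). The total is at most $t(a)+t(b)-2$. ∎

### The induction

**Proposition 4.6.** *Let $\rho$ have rank $n$ over a domain $A$ and satisfy (L1) or (L2). Assume Theorem 4.1(i) in ranks less than $n$, and suppose $\rho$ is not terminal. Then there are a domain $A'$ finite over $A$ and representations $\tau_1,\dots,\tau_r$ over $A'$, of ranks $m_j<n$ and satisfying (L1) or (L2), with the following properties.*

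1. *The representations $\rho$ and $\bigoplus\tau_j$ have the same characteristic polynomials over $A'$. At every point of $A'$, $\rho$ has a stable flag with successive quotients $\tau_1,\dots,\tau_r$.*
2. *Put $\delta=\dim A-\dim A'-t(n)+\sum t(m_j)$. If $\delta>0$, then $c(\bigoplus\tau_j)<\sum t(m_j)-\delta$.*

*Proof.* By Lemma 4.2, the reduction of $\rho$ is reducible. Note that $t(n)-\sum t(m_j)=d\sum_{i<j}m_im_j$.

We will twice use the following construction. Suppose all factors of $\rho\bmod\mathfrak p$ are residually irreducible. Let $A'$ be a finite extension of $A/\mathfrak p$ over which they are defined. Order them as $\tau_1,\dots,\tau_r$ along a composition series at the generic point. The scheme of stable flags whose graded pieces have the characteristic polynomials of the $\tau_j$ is proper and dominant over $A'$, hence surjective. Since the $\tau_j$ are irreducible at every point, property 1 holds.

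*Case 1: (L1) holds and all residual factors are isomorphic.* Apply the construction to the prime of Lemma 3.3. Then $\delta\le0$.

*Case 2: (L1) holds and the residual factors are not all isomorphic.* Choose an irreducible subrepresentation $\sigma$ of the reduction. Let $\bar V$ be the largest subrepresentation all of whose factors are $\sigma$, and let $\bar Q\ne0$ be the quotient. Write $a,b$ for their ranks.

We have $\operatorname{Hom}_G(\bar V,\bar Q)=0$. This is the tangent space, at $\bar V$, of the closed fibre of the scheme of stable flags. So the ring $B$ of Lemma 3.2 is a quotient $A/I$.

Take $A'=A/\mathfrak q$ with $\mathfrak q$ minimal over $I$. Let $\tau_1=V$ and $\tau_2=Q$ be the graded pieces over $A'$. Property 1 is clear. Lemma 3.2 gives $\delta\le h$, where $h$ is the generic dimension of $\operatorname{Hom}_G(Q,V(1))$.

Suppose $\delta>0$. Lemma 4.5 gives property 2 unless $d=a=b=1$. In that case $\bar Q\cong\bar V(1)$ and $\mathfrak q$ has height at least two. Also $p\ge5$ by (L1). Then $\rho$ is terminal by Lemma 4.3, contrary to assumption.

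*Case 3: (L2) holds.* Apply Lemma 3.2 to a residual composition series, and apply the construction to the contraction $\mathfrak p$ of $\mathfrak q$. Partition the $\tau_j$ into classes under Tate twist, of sizes $s_\alpha$.

The sum in Lemma 3.2 is at most $\sum\binom{s_\alpha}2$. The transcendence degree in Lemma 2.2(a) is bounded by the dimension of the tangent space $(\mathfrak{gl}/\operatorname{Lie}P)^G$ of the fibre. This is at most $\sum_{i<j}\dim\operatorname{Hom}_G(\tau_i,\tau_j)\le\sum\binom{s_\alpha}2$. Hence
$$\delta\le\sum s_\alpha(s_\alpha-1)\le n\sum(s_\alpha-1).$$

Only one member of each class has to be controlled, so
$$c\big(\textstyle\bigoplus\tau_j\big)\le\sum t(m_j)-d\sum(s_\alpha-1).$$
Since $d>n$, property 2 follows. ∎

*Proof of Theorem 4.1(i).* Use induction on $n$. Given $\mathfrak p\ni\varpi$, work over $A/\mathfrak p$.

If $\rho$ is terminal there, the kernel of $A\to A'$ is a controlled prime of the required dimension.

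Otherwise apply Proposition 4.6. We have $c(\bigoplus\tau_j)\le\sum t(m_j)-\delta$, by induction if $\delta\le0$ and by property 2 if $\delta>0$. So $A'$ has a controlled prime of dimension at least
$$\dim A'-\sum t(m_j)+\delta=\dim A/\mathfrak p-t(n).$$
Contract it to $A$. ∎

*Proof of Theorem 4.1(ii).* Put $w=2w_0+p$. We prove more: for any integers $N_i$, the weights of $\rho_i$ can be taken in the open interval $(N_i,N_i+wn_i)$. We use induction on $\sum n_i^2$.

If $s=0$, then (a) says that $A$ is finite over $\mathcal O$. By (b) it has a point.

Suppose $\rho_1$ is terminal. Choose a multiple $N$ of $p-1$ with $[N-w_0,N+w_0]\subset(N_1,N_1+w)$. Replace $A$ by the corresponding $A'$ and delete $\rho_1$. Conditions (a) and (b) persist, and induction applies.

Otherwise apply Proposition 4.6 to $\rho_1$. Replace $A$ by $A'$, and replace $\rho_1$ by $\tau_1,\dots,\tau_r$. Condition (a) persists, by (C2) and finiteness. If $\delta>0$, then (a), part (i), property 2 and (b) give
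$$\dim A'-1\le\dim A'/\varpi\le c\big(\textstyle\bigoplus\tau_j\big)+\sum_{i\ge2}t_i(n_i)<\sum_j t_1(m_j)-\delta+\sum_{i\ge2}t_i(n_i)\le\dim A'-1 .$$
This is impossible. So $\delta\le0$, and (b) persists.

Divide $(N_1,N_1+wn_1)$ into consecutive open intervals of lengths $wm_r,\dots,wm_1$, from bottom to top. Apply induction with these intervals for $\tau_r,\dots,\tau_1$. At the resulting point, $\rho_1$ is a successive extension of PD representations whose weights are separated by gaps of at least $2$, with the largest weights in the subobject. It is PD and regular by (P3). ∎

## 5. Extensions of representations of PD type

To use Theorem 4.1 globally, we must relate controlled primes to PD components. The following dimension count is modelled on Thorne's treatment of ordinary lifting rings over fields of large degree [T2], and on the lifting argument of [EG, Ch. 6].

**Proposition 5.1.** *Suppose $d\ge n^2$. Let $\rho$ have rank $n$ over a domain $B$ of characteristic $p$. Suppose $\rho$ has a stable flag of direct summands whose graded pieces $\tau_1,\dots,\tau_r$ are residually absolutely irreducible and of PD type. Then $\rho$ is of PD type.*

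*Proof.* A completed tensor product of PD components is $\mathcal O$-flat. Taking a suitable irreducible component, we find a characteristic zero domain $T_0$, a map $T_0\to B$, and representations of PD type over $T_0$ lifting the $\tau_j$.

Twist these by powers of $\epsilon^{p-1}$ so that the weights of each exceed those of the next by at least $2$. Over $T_1=T_0[[z_1,\dots,z_r]]$, twist the $j$-th further by the unramified character $\varphi\mapsto1+z_j$. Call the result $\tilde\tau_j$, of rank $m_j$. Map $T_1$ to $B$ by $z_j\mapsto0$.

We build universal extensions recursively, starting from $W_0=0$ and $W_1=\tilde\tau_1$. Given $W_{j-1}$ over $T_{j-1}$, put $M_j=\operatorname{Hom}(\tilde\tau_j,W_{j-1})$, of rank $e_j$. The $j$-th block column of $\rho$ is a $B$-point of $\operatorname{Spec}\operatorname{Sym}\mathcal E(M_j)$. Let $T_j$ be the completed local ring at the image of the closed point, and let $W_j$ be the universal extension over $T_j$.

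Thus $\rho$ is a pullback of $W_r$. Put $e=\sum e_j$. By the presentations in Lemma 3.1, every component of $T_r$ has dimension at least $\dim T_1+(d+1)e$. We claim that every prime $\mathfrak q\ni\varpi$ of $T_r$ satisfies
$$\dim T_r/\mathfrak q\le\dim T_1-1+(d+1)e.\tag{2}$$

Let $\mathfrak q_j\subset T_j$ be the contraction of $\mathfrak q$. Let $h_j\le j-1$ be the dimension of $\operatorname{Hom}_G(W_{j-1},\tilde\tau_j(1))$ over $\kappa(\mathfrak q)$. Lemma 2.2(a) and (1) give
$$\dim T_j/\mathfrak q_j-\dim T_{j-1}/\mathfrak q_{j-1}\le(d+1)e_j+h_j.\tag{3}$$

*Suppose some $W_j/W_{j-2}$ splits over $\kappa(\mathfrak q)$.* The $j$-th cocycle then lies in the subspace of $Z(M_j,\kappa(\mathfrak q))$ consisting of cocycles whose image in $\operatorname{Hom}(\tilde\tau_j,\tilde\tau_{j-1})$ is a coboundary. This subspace is defined over $\kappa(\mathfrak q_{j-1})$. With $m=m_jm_{j-1}$, Lemma 3.1 bounds its dimension by
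$$(d+1)(e_j-m)+(j-2)+m\le(d+1)e_j+(j-1)-d .$$
Use this bound in place of (3) at step $j$. Since $\sum_j(j-1)\le n^2\le d$, we get (2).

*Suppose none splits.* By induction on $j$, the cosocle of $W_j$ over $\kappa(\mathfrak q)$ is $\tilde\tau_j$. Indeed, a map to an irreducible representation that is nonzero on $W_{j-1}$ would kill $W_{j-2}$ and split $W_j/W_{j-2}$.

So $h_j\le1$, and $h_j=1$ forces $\tilde\tau_{j-1}\cong\tilde\tau_j(1)$. In that case, comparing determinants at $\varphi$ shows that $(1+z_j)^{m_j}(1+z_{j-1})^{-m_j}$ lies in the image of $T_0$ in $T_1/\mathfrak q_1$. Hence $T_1/\mathfrak q_1$ is finite over $(T_0/\varpi)[[z_j:h_j=0]]$. Its dimension is at most $\dim T_1-1-\sum h_j$. Together with (3), this proves (2).

So no minimal prime of $T_r$ contains $\varpi$, and $T_r\to B$ factors through a characteristic zero domain. By (P3), $W_r$ is PD at all points of that domain, with the same regular weights and inertial type. Thus $\rho$ is of PD type. ∎

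## 6. Proofs of the main results

We use the following known results, under the standing assumptions of §1.

* **(G0)** There is a presentation $R\cong\mathcal O[[x_1,\dots,x_g]]/(f_1,\dots,f_{g-D})$. This follows from obstruction theory and the global Euler characteristic formula; see [Al2].
* **(G1)** Assume (H1), and choose a PD component at each $v\mid p$. The corresponding quotient of $R$ is finite over $\mathcal O$, and its points are automorphic. See [Al2, §5], which rests on [BLGGT] and [T1].
* **(G2)** Suppose a point of $R$ becomes automorphic over a finite CM extension $L/F$ with $\zeta_p\notin L$ and $\bar\rho(G_{L(\zeta_p)})$ adequate. Then $R[1/p]$ is regular of dimension $D$ at that point [Al1, Thm. C].
* **(G3)** Assume (H2). There is a finite CM extension $F'/F$, linearly disjoint from the field cut out by $\bar\rho\oplus\omega$, over which $\bar\rho$ has an ordinary automorphic lift of level prime to $p$ [BLGGT, Prop. 3.3.1]. Such a lift is PD.

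Under (H1) put $F'=F$. In both cases, the standing assumptions and (H1) hold over $F'$. Let $\rho_v$ be the local representation at $v\mid p$ of the universal deformation.

**Lemma 6.1.** *Assume (H1) or (H2). Let $\mathfrak p\ni\varpi$ be a prime of $R$. Suppose that for each $v\mid p$, either $\mathfrak p$ is controlled for $\rho_v$ or $\rho_v\bmod\mathfrak p$ is of PD type. Then $\mathfrak p=\mathfrak m_R$.*

*Proof.* If not, enlarge $\mathfrak p$ so that $\dim R/\mathfrak p=1$. Let $B$ be the normalization of $R/\mathfrak p$ in a sufficiently large finite extension of its fraction field. It is a discrete valuation ring.

At a place where $\mathfrak p$ is controlled, saturate a composition series of $\rho_v$ over $\operatorname{Frac}B$. This gives a stable flag over $B$ whose graded pieces are residually absolutely irreducible and of PD type.

Choose a prime $\ell>n^2$ not dividing $(p-1)\,|\mathrm{GL}_n(k)|$. By the Grunwald–Wang theorem, there is a cyclic totally real extension $F_1^+/F^+$ of degree $\ell$ in which every $v\mid p$ is inert. Restriction to $F^+_{1,v}$ does not change residual images. So by Proposition 5.1, every $\rho_v\otimes B$ is of PD type over $F^+_{1,v}$.

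Put $L=F'F_1^+$. The standing assumptions hold over $L$, and so does (H1), by cyclic base change from $F'$. Let $R_L$ be the polarized deformation ring over $L$. By (G1), the image of $R_L\to B$ is finite over $\mathcal O$. It is killed by $\varpi$, so it is finite.

But $R$ is finite over $R_L$ [BLGGT, Lemma 1.2.3]. Hence $R/\mathfrak p$ is finite, a contradiction. ∎

*Proof of Theorem A.* Let $Z$ be an irreducible component of $\operatorname{Spec}R$. By (G0), $\dim Z\ge1+D=1+\sum_{v\mid p}t_v(n)$.

At a place satisfying (L0), the lifting ring is regular. By (P1) and (P2) it has a PD component of codimension $t_v(n)$. Applying Lemma 2.1 at these places, we obtain an integral closed subscheme $\operatorname{Spec}A\subset Z$ over which their $\rho_v$ are of PD type. It satisfies $\dim A\ge1+\sum' t_v(n)$, where the sum runs over the remaining places above $p$.

The remaining $\rho_v$ satisfy (L1) or (L2). Lemma 6.1 is condition (a) of Theorem 4.1(ii) for them. So $Z$ has a point $x$ that is PD of regular weight at every $v\mid p$.

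By (G1) over $F'$, the point $x$ becomes automorphic over $F'$. By (G2), $R[1/p]$ is regular of dimension $D$ at $x$. Hence $Z$ is the only component through $x$, and $\dim Z=1+D$. Moreover $R$ is reduced and of characteristic zero at the generic point of $Z$.

This holds for every $Z$. By (G0), $R$ is then a complete intersection, so it has no embedded primes. It is therefore reduced and $\mathcal O$-flat. ∎

*Proof of Theorem B.* Adding a split place to $S$ embeds $\mathfrak X$ as a union of components of the larger space, by Theorem A. So we may assume that $S$ contains a place not above $p$.

By (U), there is a definite unitary group $\mathbf G/F^+$ that is quasi-split at all finite places. Base change and descent identify automorphic points with points coming from $\mathbf G$, with level hyperspecial outside $S$ [HMS, §4.4].

Use Theorem A to choose an automorphic point $x_Z$ on each component $Z$. Put $U_p=\prod_{v\mid p}\mathrm{GL}_n(\mathcal O_{F_v^+})$. Choose a tame level $U^p$ so small that all the $x_Z$ occur at this tame level, and that $U_p$ acts freely on $\mathbf G(F^+)\backslash\mathbf G(\mathbf A_{F^+}^\infty)/U^p$. Let $\mathcal A$ be the set of automorphic points of level $U^pU_p$.

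We show that $\mathcal A$ meets every $Z$, by a standard argument of Emerton (compare [EP]). The space $H$ of continuous $\mathcal O[1/p]$-valued functions on this double quotient is a finite sum of copies of $C(U_p,\mathcal O[1/p])$. Polynomial functions are dense in the latter, so the $U_p$-algebraic vectors are dense in $H$. The same holds for the summand $H_{\bar\rho}$, on which $R$ acts through the Hecke algebra.

After extension of scalars, the $U_p$-algebraic vectors of $H_{\bar\rho}$ are a sum of eigenspaces for points of $\mathcal A$. An element of $R$ vanishing on $\mathcal A$ therefore kills $H_{\bar\rho}$, and so it vanishes at $x_Z$. Thus $x_Z$ lies in the closure of $\mathcal A$ in $\operatorname{Spec}R$. Since $x_Z$ lies on no other component, $Z$ contains a point of $\mathcal A$. By (G2), that point also lies on no other component.

The irreducible components of $\mathfrak X$ are the generic fibres of the components $Z$ ([Co, Thm. 2.3.1]; see [Al2, §1.2]). The closure of $\mathcal A$ in $\mathfrak X$ is a union of irreducible components [HMS, Thm. 4.1]. By the previous paragraph it contains all of them. ∎

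Since $R$ is reduced, this proof also shows that $R$ acts faithfully on $H_{\bar\rho}$. That is, $R$ is isomorphic to the big Hecke algebra of tame level $U^p$ at $\bar\rho$.

*Proof of Corollary C.* Condition (L) is automatic, so it suffices to check (H1). We use a congruence to supercuspidal types, as in [EP].

Choose a sufficiently small $U^p$ with $H_{\bar\rho}\ne0$. The corresponding space of smooth mod $\varpi$ forms has a nonzero vector fixed by the pro-$p$ Iwahori subgroup $I_1\subset U_p$.

Let $\theta:I_1\to\mu_p\subset\mathcal O^\times$ be a product of affine generic characters. It is trivial modulo $\varpi$. Since $I_1$ acts freely, the $\mathcal O$-valued forms of weight zero and type $\theta$ reduce onto the $I_1$-invariant mod $\varpi$ forms. So $\bar\rho$ has an automorphic lift of weight zero and type $\theta$.

This lift is supercuspidal above $p$ (these are the simple supercuspidals of [GR]). By local–global compatibility, it is potentially crystalline with consecutive Hodge–Tate weights. Such representations are PD, by [GK, Lemma 4.4.1] for $n=2$ and by the recent theorem of Bartlett–Le Hung–Levin [BLL, Thm. 1.1] for $n=3$ and $p\ge5$. ∎
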